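# The optimal Wegner estimate for arbitrarily deformed Wigner matrices, and the Farrell–Vershynin conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be an $n\times n$ symmetric random matrix with independent entries of bounded density. Farrell and Vershynin conjectured that $\|(A+R)^{-1}\|=O(\sqrt n)$ with high probability, uniformly over deterministic symmetric $A$. We show that the conjecture is false as stated: the true order in their class is $n$. We then prove the conjectured bound, and the optimal Wegner estimate, when the diagonal densities have an integrable decreasing envelope and the off-diagonal entries are uniformly non-degenerate. The off-diagonal entries need neither densities nor moments; for example, they may be i.i.d. with any non-constant law. It follows that the density of states of non-Gaussian random band matrices is bounded uniformly in the bandwidth, in every dimension.

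## 1. Introduction

Write $\mathcal N_H(I)$ for the number of eigenvalues of a Hermitian matrix $H$ in an interval $I$. Let $H=A+R$, where $A$ is deterministic and $R$ has independent entries of order one on and above the diagonal. We ask whether

$$
\mathbb E\,\mathcal N_H(I)\le C\sqrt n\,|I|,\qquad \mathbb P\big(\|H^{-1}\|\ge t\sqrt n\big)\le C/t, \tag{1}
$$

with $C$ independent of $n$ and $A$. The order $\sqrt n$ is optimal, as the GOE with $A=0$ shows.

### Previous results

**General laws, arbitrary shifts.** If the diagonal entries have densities bounded by $K$, Wegner's estimate [We] gives $\mathbb E\,\mathcal N_H(I)\le Kn|I|$, and hence $\|H^{-1}\|=O(n)$. Farrell and Vershynin [FV] assumed that all entries have bounded densities. They proved a bound of order $n^2$ by another method and conjectured the order $\sqrt n$, as in the non-symmetric Gaussian theorem of Sankar, Spielman and Teng [SST].

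**Gaussian laws.** Aizenman, Peled, Schenker, Shamis and Sodin [APSSS] proved (1) for the GOE and GUE. See also Bourgain [B] for the GOE and Pchelin [Pc] for the GUE. These results rely on the invariance of the Gaussian ensembles.

**Restricted shifts.** Erdős, Schlein and Yau [ESY] proved (1) for smooth complex entries and scalar $A$ in the bulk; see also [MS]. For subgaussian entries and $\|A\|=O(\sqrt n)$, Vershynin [V] obtained the tail bound $Ct^{-1/9}+2e^{-n^c}$. For $A=0$, Campos, Jenssen, Michelen and Sahasrabudhe [CJMS] obtained $C/t+e^{-cn}$. Nguyen [N] proved polynomial bounds for polynomially bounded $A$.

**Non-symmetric matrices.** Tikhomirov [T] proved the second bound in (1) for matrices with independent rows whose three-dimensional marginal densities decay like $|x|^{-2000}$.

To my knowledge, for symmetric noise without a Gaussian component, the best bound uniform in $A$ was still Wegner's, of order $n$.

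### New results

Let $\mathbb F=\mathbb R$ or $\mathbb C$. Let $H$ be an $n\times n$ Hermitian matrix over $\mathbb F$ with independent entries $(H_{ij})_{i\le j}$. We use two hypotheses.

**(D)** There are a nonincreasing integrable function $F:[0,\infty)\to[0,\infty)$ and real numbers $\zeta_i$ such that $H_{ii}$ has a density $f_i(x)\le F(|x-\zeta_i|)$.

**(O)** There is $\kappa\in(0,1]$ with the following property. For $i<j$, let $Z$ be the difference of two independent copies of $H_{ij}$. Then for every $\theta\in\mathbb F$ with $|\theta|=1$,
$$\mathbb P\big(|Z|\le1/\kappa,\ |\operatorname{Re}\theta Z|\ge\kappa\big)\ge\kappa .$$

Adding a deterministic Hermitian matrix over $\mathbb F$ preserves both hypotheses, with the same $F$ and $\kappa$.

**Theorem 1.** Under (D) and (O) there is $C=C(\kappa,F)$ such that, for all $n$, all intervals $I$ and all $t>0$,
$$\mathbb E\,\mathcal N_H(I)\le C\sqrt n\,|I|,\qquad \mathbb P\big(\|H^{-1}\|_{\rm HS}\ge t\sqrt n\big)\le C/t .$$
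In particular, (1) holds uniformly in the shift $A$.

Hypothesis (D) holds for every bounded unimodal density, and for every density that is $O((1+|x|)^{-1-\delta})$ with $\delta>0$. Hypothesis (O) holds for every non-constant real law when $\mathbb F=\mathbb R$, and for every law not supported on a line when $\mathbb F=\mathbb C$. Thus the theorem covers uniform, exponential and Cauchy entries. It also covers off-diagonal signs with a continuous diagonal.

Hypothesis (D) cannot be weakened to boundedness of the density.

**Theorem 2.** There is a probability density $f\le1$ with the following properties, for real symmetric $R$ with independent entries.

(a) Let the diagonal entries have density $f$ and the off-diagonal entries be uniform on $[0,1]$. For $n=2^k$, $k\ge1$,
$$\mathbb P\big(\|(R-4n^2)^{-1}\|\ge n/2\big)\ge 1/e .$$

(b) Let all entries have density $f$. For every $n$,
$$\sup_{E\in\mathbb R,\ T>0}\ T\,\mathbb P\big(\|(R-E)^{-1}\|\ge T\big)\ge n/4 .$$

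So the conjecture of [FV] fails in its literal generality, and Wegner's order $n$ is sharp there.

**Corollary 3.** Let $H$ be Hermitian with independent entries satisfying (D). Partition its index set into blocks $\Lambda_\alpha$, and assume (O) only for pairs in the same block. Then
$$\mathbb E\,\mathcal N_H(I)\le C(\kappa,F)\,|I|\sum_\alpha\sqrt{|\Lambda_\alpha|}.$$
In particular, let $R$ be indexed by $\{1,\dots,M\}^d$ and have independent entries satisfying (D). Suppose (O) holds whenever $0<|x-y|_\infty\le W$, for an integer $1\le W\le M$. Then for every deterministic Hermitian $A$ over $\mathbb F$,
$$M^{-d}\,\mathbb E\,\mathcal N_{A+W^{-d/2}R}(I)\le C(\kappa,F,d)\,|I| .$$

The Gaussian case is due to [Pc, PSSS]. A bound uniform in $W$ was expected for general entries [S, Pc], but Wegner's argument loses a factor $W^{d/2}$.

We do not treat discrete diagonal entries, for which a shift-independent bound is impossible (see Rudelson's example in [FV]). Nor do we extend the Minami-type or fixed-vector estimates of [APSSS].

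### Method

We start from the key idea of [ESY]. Remove one row and column, and use the anti-concentration of the real quadratic form $h^*(B-E)^{-1}h$ in the removed column $h$. The relevant scale is set by the few eigenvalues of the minor $B$ nearest to $E$.

In [ESY], the local semicircle law locates those eigenvalues and smoothness gives the anti-concentration. Neither is available here. We replace them by three steps.

1. We obtain anti-concentration from the sensitivity of the quadratic form to sign flips (Section 3).
2. We let each minor determine its own spectral scale. A trace identity then shows that few rows can be poorly anti-concentrated near $E$ (Section 4).
3. A rigidity property of random sign matrices shows that every eigenvector has constant mass on rows to which these estimates apply (Section 5).

## 2. Reduction to two propositions

Constants $C,c>0$ depend only on $\kappa$ and $F$, and so does the threshold in "$n$ large".

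### Random signs

We use a standard symmetrization. For $i<j$, take independent copies $Y,Y'$ of $H_{ij}$ and an independent uniform sign $\varepsilon_{ij}$. Put
$$(a_{ij},d_{ij})=\begin{cases}\big(\tfrac{Y+Y'}2,\tfrac{Y-Y'}2\big)&\text{if }|Y-Y'|\le1/\kappa,\\ (Y,0)&\text{otherwise.}\end{cases}$$
By exchangeability, $a_{ij}+\varepsilon_{ij}d_{ij}$ has the law of $H_{ij}$. We may therefore assume that
$$H_{ij}=a_{ij}+x_{ij},\qquad x_{ij}=\varepsilon_{ij}d_{ij}.$$
Extend $a,d,x$ by Hermitian symmetry and $\varepsilon$ by symmetry. For every unit $\theta\in\mathbb F$,
$$|d_{ij}|\le\frac1{2\kappa},\qquad \mathbb P\big(|\operatorname{Re}\theta d_{ij}|\ge\kappa/2\big)\ge\kappa. \tag{2}$$

### Schur complements

Let $B_i$ be $H$ with row and column $i$ removed, and let $h_i=(H_{ji})_{j\ne i}$. For real $E\notin\operatorname{spec}B_i$, define
$$s_i(E)=h_i^*(B_i-E)^{-1}h_i,\qquad g_i(E)=\big(1+|(B_i-E)^{-1}h_i|^2\big)^{1/2}.$$
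Let $s_i^{\,j}(E)$ be the value of $s_i(E)$ after $\varepsilon_{ij}$ is flipped, and put
$$V_i(E)=\sum_{j\ne i}\min\big(1,\ |s_i^{\,j}(E)-s_i(E)|^2\big).$$
None of these quantities depends on $H_{ii}$.

Almost surely $H$ has simple spectrum. For each fixed $E$, almost surely all principal submatrices of $H-E$ are invertible. Indeed, the relevant discriminant and determinants are nonzero polynomials in the diagonal entries.

Let $\lambda$ be a simple eigenvalue with unit eigenvector $v$. The adjugate of $H-\lambda$ is a nonzero multiple of $vv^*$. Hence $v_i\ne0$ exactly when $\lambda\notin\operatorname{spec}B_i$, and in that case
$$(B_i-\lambda)^{-1}h_i=-(v_j/v_i)_{j\ne i},\qquad g_i(\lambda)=1/|v_i|. \tag{3}$$

The next lemma is the classical spectral averaging formula. It does not use (O).

**Lemma 4.** Let $\Phi(E)\ge0$ be a measurable function of $E$ and of the random variables other than $H_{ii}$. Summing over eigenvalues $\lambda$ with unit eigenvectors $v$, we have
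$$\mathbb E\sum_{\lambda\in I}|v_i|^2\Phi(\lambda)=\int_I\mathbb E\big[f_i(E+s_i(E))\,\Phi(E)\big]\,dE .$$

*Proof.* Condition on everything except $H_{ii}$. The eigenvalues with $v_i\ne0$ are the solutions of $H_{ii}=\psi(\lambda)$, where $\psi(E)=E+s_i(E)$. We have $\psi'=g_i^2$, so $\psi'(\lambda)=|v_i|^{-2}$. Now change variables $H_{ii}=\psi(E)$ on each component of $\mathbb R\setminus\operatorname{spec}B_i$. ∎

For a Hermitian matrix $M$ and $\eta>0$, put
$$k_M(\eta)=\operatorname{Tr}\ \eta^2(M^2+\eta^2)^{-1}.$$
If $M$ is invertible, this increases strictly and continuously from $0$ to $\dim M$. It is the integral over $u\in(0,1)$ of the number of eigenvalues in the interval $\{x:\eta^2/(x^2+\eta^2)>u\}$. Interlacing therefore gives
$$|k_{H-E}(\eta)-k_{B_i-E}(\eta)|\le1. \tag{4}$$

### Useful rows

Set $r=n^{1/10}$ and $c_1=\kappa^3/1024$. Call the index $i$ **useful at $E$** if $E\notin\operatorname{spec}B_i$ and at least one of the following holds:

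- **(L)**, localized: $g_i(E)\le n^{1/6}$.
- **(X)**, exceptional: $k_{B_i-E}(1/g_i(E))>r$.
- **(S)**, sensitive: $V_i(E)\ge c_1g_i(E)^2$.

This property does not depend on $H_{ii}$. Fix $b\ge1$ with $\int_b^\infty F\le1/4$, so that $\mathbb P(|H_{ii}-\zeta_i|\le b)\ge1/2$.

**Proposition 5.** For $n$ large, all $E\in\mathbb R$ and all $L\ge b$,
$$\sum_i\mathbb P\big(i\text{ is useful at }E,\ |E+s_i(E)-\zeta_i|\le L\big)\le CL\sqrt n .$$

**Proposition 6.** For $n$ large there is an event $\Omega$, depending only on $(x_{ij})$, with $\mathbb P(\Omega^c)\le1/n$ and the following property. On $\Omega$, every simple eigenvalue $\lambda$ with unit eigenvector $v$ satisfies
$$\sum_{i\text{ useful at }\lambda}|v_i|^2\ge\kappa/256 .$$

*Proof of Theorem 1.* Lemma 4 with $\Phi=1$ gives $\mathbb E\,\mathcal N_H(I)\le nF(0)|I|$, which suffices for bounded $n$. For $n$ large, the choice $\Phi=\mathbf 1_{\Omega^c}$ gives
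$$\mathbb E[\mathcal N_H(I)\mathbf 1_{\Omega^c}]\le F(0)|I|.$$
By Proposition 6 and Lemma 4,
$$\mathbb E[\mathcal N_H(I)\mathbf 1_\Omega]\le\frac{256}\kappa\int_I\sum_i\mathbb E\Big[F\big(|E+s_i(E)-\zeta_i|\big)\mathbf 1_{\{i\text{ useful at }E\}}\Big]dE .$$
Since $F$ is nonincreasing,
$$F(u)\le F(0)\mathbf 1_{\{u\le b\}}+\sum_{k\ge1}F(2^{k-1}b)\mathbf 1_{\{u\le2^kb\}}.$$
By Proposition 5, the integrand is therefore at most
$$C\sqrt n\Big(bF(0)+\sum_{k\ge1}2^kb\,F(2^{k-1}b)\Big)\le C\sqrt n\Big(bF(0)+4\int_0^\infty F\Big).$$
This proves the first bound. For the second, Markov's inequality and the first bound give
$$\mathbb P(\|H^{-1}\|_{\rm HS}\ge T)\le\mathbb E\,\mathcal N_H\big([-\tfrac1T,\tfrac1T]\big)+T^{-2}\,\mathbb E\sum_{|\lambda|>1/T}\lambda^{-2}\le\frac{C\sqrt n}T .\qquad∎$$

## 3. Quadratic polynomials of random signs

In this section all constants are absolute, and $\varepsilon$ is uniform on $\{\pm1\}^N$. We write $\varepsilon^S$ for $\varepsilon$ with the coordinates in $S$ flipped, and $\varepsilon^j=\varepsilon^{\{j\}}$. We use hypercontractivity [O'D, Theorem 9.21]: if $\deg\phi\le d$ and $p\ge2$, then $\|\phi\|_p\le(p-1)^{d/2}\|\phi\|_2$.

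We also need the asymptotic Gotsman–Linial bound, recently proved in [OAI].

**Theorem 7 ([OAI]).** If $p$ is a real polynomial of degree at most $d$ with no zeros on the cube, then
$$\sum_j\mathbb P\big(p(\varepsilon)p(\varepsilon^j)<0\big)\le8d\sqrt N .$$

Since [OAI] is a preprint, a proof is included in the appendix. Deriving anti-concentration from sensitivity bounds is an idea of Meka, Nguyen and Vu [MNV]; see also [G]. We need a version involving the sensitivity at the random point itself. For a real polynomial $q$, put
$$V_q(\varepsilon)=\sum_j\min\big(1,\ |q(\varepsilon^j)-q(\varepsilon)|^2\big).$$

**Lemma 8.** Let $\deg q\le2$, $\Gamma>0$ and $L\ge1$. For every interval $J$ of length $2L$,
$$\mathbb P(q\in J,\ V_q\ge\Gamma^2)\le CL/\Gamma .$$

*Proof.* By covering $J$, it suffices to prove the bound $C/\Gamma$ for a closed interval $J$ of length one. We may assume $\Gamma^2\ge400$.

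*Noise rarely moves $q$ out of $J$.* Let $K$ be a positive integer, and let $S$ contain each coordinate independently with probability $1/K$. We claim that
$$\mathbb P\big(q(\varepsilon)\in J,\ q(\varepsilon^S)\notin J\big)\le C/\sqrt K. \tag{5}$$
This is Peres's argument [O'D, §5.5]. Assign each coordinate $j$ an independent uniform class $\pi(j)\in\{1,\dots,K\}$. Given $\varepsilon$ and $\pi$, the function $z\mapsto q((\varepsilon_jz_{\pi(j)})_j)$ has degree at most two on $\{\pm1\}^K$. Apply Theorem 7 at thresholds just outside the two endpoints of $J$. For uniform $z$, flipping a uniformly chosen coordinate of $z$ then changes membership in $J$ with probability at most $C/\sqrt K$. After averaging over $\varepsilon$ and $\pi$, the two points being compared have the law of $(\varepsilon,\varepsilon^S)$. This proves (5).

*At a sensitive point, noise often does so.* Put $M=\lfloor\Gamma^2/400\rfloor$, and fix $\varepsilon$ with $V_q(\varepsilon)\ge\Gamma^2$. In terms of $u=\mathbf 1_S$,
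$$P(u):=q(\varepsilon^S)-q(\varepsilon)=\sum_j\alpha_ju_j+\sum_{j<k}\alpha_{jk}u_ju_k,\qquad \alpha_j=q(\varepsilon^j)-q(\varepsilon).$$
Choose a random set $T$ of density $1/M$. The sum $\sum_{j\in T}\min(1,\alpha_j^2)$ has mean at least $400$ and variance at most its mean. So, with probability at least $1/2$,
$$\sum_{j\in T}\alpha_j^2\ge200.$$

Fix such a $T$, and put $\alpha_j'=\sum_{k\in T\setminus\{j\}}\alpha_{jk}$, where $\alpha_{kj}=\alpha_{jk}$. Let $S$ be a random subset of $T$ of density $t\in\{\frac14,\frac12\}$. Expanding $P$ in the centered variables $u_j-t$ gives
$$\mathbb E_tP^2\ge t(1-t)\sum_{j\in T}(\alpha_j+t\alpha_j')^2 .$$
Since $\alpha=2(\alpha+\frac14\alpha')-(\alpha+\frac12\alpha')$, one of the two values of $t$ satisfies
$$\mathbb E_tP^2\ge\tfrac3{16}\cdot\tfrac{200}9>4.$$
Each $u_j$ can be written as a fair bit or a product of two fair bits. Thus $P$ has degree at most four in uniform signs. Hypercontractivity and the Paley–Zygmund inequality give $\mathbb P_t(|P|>1)\ge c$ for this $t$.

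If $q(\varepsilon)\in J$ and $|P|>1$, then $q(\varepsilon^S)\notin J$. Unconditionally, $S$ has density $t/M$. Sum over the two values of $t$, average over $T$ and $\varepsilon$, and apply (5) with $K=2M$ and $K=4M$. We obtain
$$c\,\mathbb P(q\in J,\ V_q\ge\Gamma^2)\le C/\sqrt M\le C'/\Gamma.\qquad∎$$

The next lemma lets us combine this small-ball bound with a large-deviation bound.

**Lemma 9.** In the setting of Lemma 8, every real polynomial $\phi$ of degree at most two satisfies
$$\mathbb E\big[\phi^{10}\,\mathbf 1\{q\in J,\ V_q\ge\Gamma^2\}\big]\le C\,\frac L\Gamma\,\|\phi\|_2^{10}.$$

*Proof.* For $\Gamma^2\le72$ this is hypercontractivity. Otherwise, color the coordinates independently and uniformly with three colors. Let $V^{(a)}$ be the part of the sum $V_q$ coming from color $a$.

Fix $\varepsilon$ with $V_q\ge\Gamma^2$. Over the coloring, $V^{(a)}$ has mean $V_q/3$ and variance at most $V_q/3$. So all three parts are at least $\Gamma^2/6$ with probability at least $1-36/\Gamma^2\ge1/2$.

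For a fixed coloring, each multilinear monomial of $\phi$ misses some color. Grouping monomials gives $\phi=\phi_1+\phi_2+\phi_3$, where $\phi_a$ does not involve color $a$ and $\|\phi_a\|_2\le\|\phi\|_2$. The expectation in the lemma is therefore at most
$$2\cdot3^9\sum_{a=1}^3\mathbb E\big[\phi_a^{10}\,\mathbf 1\{q\in J,\ V^{(a)}\ge\Gamma^2/6\}\big].$$
In term $a$, condition on the coloring and on the signs of the other two colors. This fixes $\phi_a$, and Lemma 8 bounds the conditional probability by $CL/\Gamma$. Finally, $\|\phi_a\|_{10}\le9\|\phi\|_2$ for each coloring. ∎

## 4. Proof of Proposition 5

Replacing $H$ by $H-E$ and $\zeta_i$ by $\zeta_i-E$, we may assume $E=0$.

Fix $i$, and drop it from the notation where convenient. Let $\mathcal G_i$ be generated by $B=B_i$ and $(a_{ji},d_{ji})_{j\ne i}$. Given $\mathcal G_i$,
$$h=a+D\varepsilon,\qquad a=(a_{ji})_{j\ne i},\quad D=\operatorname{diag}(d_{ji})_{j\ne i},$$
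where $\varepsilon$ is a vector of uniform signs. The entry $H_{ii}$ is independent of $\mathcal G_i$ and $\varepsilon$. The quantity $s=s_i(0)$ is a real polynomial of degree at most two in $\varepsilon$, and $V_s=V_i(0)$.

### Step 1: a scale chosen by the minor

For a parameter $1\le\ell\le n^{1/4}$, define $\eta=\eta_i$ by
$$k_B(\eta)=\ell .$$
This number is $\mathcal G_i$-measurable. Put
$$S=(B^2+\eta^2)^{-1/2},\qquad \gamma=(1+|Sh|^2)^{1/2},\qquad \tau=h^*BS^2h .$$
We have $S^2\le B^{-2}$, $\|S\|\le1/\eta$ and $B^{-1}-BS^2=\eta^2B^{-1}S^2$. Hence
$$\gamma\le g,\qquad |s-\tau|\le\eta^2\,|B^{-1}h|\,|S^2h|\le g\,\eta\gamma. \tag{6}$$

For $y>0$, define
$$w_i(y)=\big(y^2(H^2+y^2)^{-1}\big)_{ii}=y\operatorname{Im}\big((H-\mathrm iy)^{-1}\big)_{ii}.$$
This is nondecreasing in $y$. The Schur complement formula gives $((H-\mathrm i\eta)^{-1})_{ii}=(H_{ii}-\tau-\mathrm i\eta\gamma^2)^{-1}$, so
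$$\frac1{w_i(\eta)}=\gamma^2+\frac{(H_{ii}-\tau)^2}{\eta^2\gamma^2}. \tag{7}$$

Define $\eta_*$ by $k_H(\eta_*)=\ell+1$. By (4), $\eta_i\le\eta_*$ for every $i$. Therefore, almost surely,
$$\sum_iw_i(\eta_i)\le\sum_iw_i(\eta_*)=\ell+1. \tag{8}$$
This inequality replaces the local semicircle law.

### Step 2: concentration at that scale

Let
$$\sigma^2=\mathbb E[\gamma^2\mid\mathcal G_i]=1+|Sa|^2+\|SD\|_{\rm HS}^2 .$$
Call $i$ **regular** if $\eta^2\sigma^2\ge\kappa^3\ell/8$. This is a $\mathcal G_i$-measurable event.

We have $\eta^2\|SD\|_{\rm HS}^2=\sum_jp_j|d_{ji}|^2$, where the numbers $p_j=\eta^2(S^2)_{jj}$ lie in $[0,1]$ and sum to $\ell$. Given $B$, the events $|d_{ji}|\ge\kappa/2$ are independent, and each has probability at least $\kappa$ by (2). Chernoff's inequality gives
$$\mathbb P(i\text{ is not regular})\le e^{-\kappa\ell/8}. \tag{9}$$

For a $\mathcal G_i$-measurable Hermitian matrix of the form $T=T_0S$, expansion in $\varepsilon$ gives
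$$\operatorname{Var}(h^*Th\mid\mathcal G_i)\le4|D^*Ta|^2+2\|D^*TD\|_{\rm HS}^2\le C\|T_0\|^2\sigma^2 .$$
Take $T_0=S$ and $T_0=BS$, whose norms are at most $1/\eta$ and $1$. It follows that, for regular $i$, the quadratic polynomials
$$\phi_1=\frac{2(\gamma^2-\sigma^2)}{\sigma^2},\qquad \phi_2=\frac{\tau-\mathbb E[\tau\mid\mathcal G_i]}{\sqrt\ell\,\sigma}$$
have conditional $L^2$ norms at most $C\ell^{-1/2}$.

Let $\mathcal T$ be the set of sign vectors with $|\phi_1|\le1$ and $|\phi_2|\le1$. On $\mathcal T$ we have $\sigma^2/2\le\gamma^2\le2\sigma^2$. Also $\mathbf 1_{\mathcal T^c}\le\phi_1^{10}+\phi_2^{10}$. For regular $i$ and any $\Gamma>0$, hypercontractivity and Lemma 9 give
$$\mathbb P(\varepsilon\notin\mathcal T\mid\mathcal G_i)\le C\ell^{-5}, \tag{10}$$
$$\mathbb P\big(\varepsilon\notin\mathcal T,\ |s-\zeta_i|\le L,\ V_i\ge c_1\Gamma^2/4\ \big|\ \mathcal G_i\big)\le C\frac L\Gamma\,\ell^{-5}. \tag{11}$$
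Fix a constant $\ell_0$ such that the right side of (10) is at most $1/2$ for $\ell\ge\ell_0$.

### Step 3: exceptional rows

Take $\ell=r$. Condition (X) says that $1/g>\eta$, which implies $\eta\gamma<1$ by (6). On the other hand, if $i$ is regular and $\varepsilon\in\mathcal T$, then $\eta^2\gamma^2\ge\kappa^3r/16>1$ for $n$ large. By (9) and (10),
$$\sum_i\mathbb P(i\text{ satisfies (X)})\le Cnr^{-5}=C\sqrt n. \tag{12}$$

### Step 4: few rows are active

Let $\Gamma\ge b$ and $\ell_0\le\ell\le n^{1/4}$. Call $i$ **active** if it is regular and some sign vector $\varepsilon_0\in\mathcal T$ satisfies
$$|s(\varepsilon_0)-\zeta_i|\le\Gamma,\qquad g(\varepsilon_0)\le\Gamma .$$
This event is $\mathcal G_i$-measurable. We claim that
$$\sum_i\mathbb P(i\text{ is active})\le C\Gamma^2\ell. \tag{13}$$

Suppose $i$ is active. Applying (6) at $\varepsilon_0$ gives
$$\sigma\le2\Gamma,\qquad |\tau(\varepsilon_0)-\zeta_i|\le\Gamma+2\Gamma\eta\sigma.$$
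With conditional probability at least $1/4$, the actual signs lie in $\mathcal T$ and $|H_{ii}-\zeta_i|\le b$. In that case
$$|H_{ii}-\tau(\varepsilon)|\le b+\Gamma+2\Gamma\eta\sigma+2\sqrt\ell\,\sigma\le C\Gamma\eta\sigma ,$$
where we used regularity in the form $1\le\sqrt\ell\le C\eta\sigma$. Now (7) gives $w_i(\eta_i)\ge c/\Gamma^2$.

Hence $\mathbb P(i\text{ is active})\le C\Gamma^2\,\mathbb E\,w_i(\eta_i)$. Summing over $i$ and using (8) proves (13).

### Step 5: summation over scales

The proposition is trivial for $L\ge\sqrt n$, so assume $b\le L<\sqrt n$. For $\Gamma\ge L$, define
$$A_i(\Gamma)=\{|s_i-\zeta_i|\le L,\ g_i\le\Gamma\},\qquad A_i'(\Gamma)=A_i(\Gamma)\cap\{V_i\ge c_1\Gamma^2/4\}.$$
Lemma 8 gives
$$\mathbb P(A_i'(\Gamma)\mid\mathcal G_i)\le CL/\Gamma. \tag{14}$$

If $i$ is regular and not active, then $A_i(\Gamma)$ forces $\varepsilon\notin\mathcal T$, so (10) and (11) apply. For the remaining $i$, bound the conditional probabilities by $1$ and by (14), and use (9) and (13). This yields
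$$\sum_i\mathbb P(A_i(\Gamma))\le C(\Gamma^2\ell+n\ell^{-3}),\qquad \sum_i\mathbb P(A_i'(\Gamma))\le C\frac L\Gamma(\Gamma^2\ell+n\ell^{-3}).$$
These bounds also hold for $1\le\ell<\ell_0$: the first trivially, and the second by (14). For $L\le\Gamma\le\sqrt n$, choose $\ell=(\sqrt n/\Gamma)^{1/2}$ to get
$$\sum_i\mathbb P(A_i(\Gamma))\le Cn^{1/4}\Gamma^{3/2},\qquad \sum_i\mathbb P(A_i'(\Gamma))\le CLn^{1/4}\Gamma^{1/2}. \tag{15}$$

Put $\Gamma_0=\max(L,n^{1/6})$ and $\Gamma_k=2^k\Gamma_0$. Suppose $i$ is useful and $|s_i-\zeta_i|\le L$. Then (X) holds, or $A_i(\Gamma_0)$ holds, or (S) holds with $\Gamma_k/2<g_i\le\Gamma_k$ for some $k\ge1$. In the last case $A_i'(\Gamma_k)$ holds. By (12), (14) and (15), the sum in the proposition is at most
$$C\sqrt n+Cn^{1/4}\Gamma_0^{3/2}+CL\sum_{\Gamma_k\le\sqrt n}n^{1/4}\Gamma_k^{1/2}+CL\sum_{\Gamma_k>\sqrt n}\frac n{\Gamma_k}\ \le\ C'L\sqrt n .\qquad∎$$

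## 5. Proof of Proposition 6

We first show that no large principal submatrix of $(x_{ij})$ is almost always opposite in sign to a matrix of low rank. The counting idea is that of Alon, Frankl and Rödl [AFR].

It uses Warren's theorem [Wa]: if $p\ge k$, then $p$ real polynomials of degree at most $d$ in $k$ variables realize at most $(4edp/k)^k$ sign patterns in $\{\pm1\}^p$.

Put $m=\lfloor n^{1/8}\rfloor$.

**Lemma 10.** For $n$ large, the following event $\Omega$ has probability at least $1-1/n$. For every set $U$ of $m$ indices, all unit numbers $(\theta_i)_{i\in U}$ in $\mathbb F$, and every real $U\times U$ matrix $W$ of rank at most $10r$, at least $\frac\kappa4\binom m2$ pairs $i<j$ in $U$ satisfy
$$|\operatorname{Re}(\bar\theta_ix_{ij}\theta_j)|\ge\kappa/4,\qquad W_{ij}\operatorname{Re}(\bar\theta_ix_{ij}\theta_j)\ge0. \tag{16}$$

*Proof.* Put $\omega_{ij}=1$ if $W_{ij}\ge0$, and $\omega_{ij}=-1$ otherwise. Adding a small positive constant to every entry of $W$ shows that $\omega$ is the strict sign pattern of a matrix of rank at most $\rho=\lfloor10r\rfloor+1$. The entries of such a matrix are quadratic polynomials in $2\rho m$ variables. By Warren's theorem there are at most $(4em)^{2\rho m}$ possible patterns $\omega$.

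Fix a $\kappa^2/4$-net of the unit numbers in $\mathbb F$. Fix $U$, a pattern $\omega$, and phases $\theta_i$ in the net. By (2), the events
$$\omega_{ij}\operatorname{Re}(\bar\theta_ix_{ij}\theta_j)\ge\kappa/2,\qquad i<j,$$
are independent, and each has probability at least $\kappa/2$. By Chernoff's inequality, at least $\frac\kappa4\binom m2$ of them occur, except with probability $e^{-cm^2}$.

The number of choices is at most $n^mC^m(4em)^{2\rho m}\le\exp(Cn^{9/40}\log n)$, whereas $m^2\asymp n^{10/40}$. A union bound therefore applies. Passing from the net to arbitrary phases changes each real part by at most $\kappa/4$, because $|x_{ij}|\le1/(2\kappa)$. ∎

The rest of the argument is deterministic. Work on $\Omega$. Let $\lambda$ be a simple eigenvalue with unit eigenvector $v$, and regard $\mu_i=|v_i|^2$ as a probability measure on the indices. All quantities $s_i,g_i,V_i$ are evaluated at $\lambda$.

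Let $U_0$ be the set of indices with $v_i\ne0$ that satisfy neither (L) nor (X). If $\mu(U_0)\le1/2$ we are done, so assume $\mu(U_0)>1/2$. Put $\beta=\max_{i\in U_0}|v_i|$. By (3), $\beta<n^{-1/6}$.

### Step 1: splitting the pseudo-inverse

An index attaining $\beta$ fails (X). So (3) and (4) give
$$k_{H-\lambda}(\beta)\le r+1\le2r.$$
Let $G$ be the pseudo-inverse of $H-\lambda$. Write $G=G'+G''$, where $G'$ comes from the nonzero eigenvalues of $H-\lambda$ in $[-\beta,\beta]$.

Each such eigenvalue contributes at least $1/2$ to $k_{H-\lambda}(\beta)$. An eigenvalue $\nu$ with $|\nu|>\beta$ contributes at least $\beta^2/(2\nu^2)$. Therefore
$$\operatorname{rank}G'\le4r,\qquad \|G''\|_{\rm HS}^2\le4r/\beta^2. \tag{17}$$

### Step 2: the effect of one flip

For $i\in U_0$, let $Q$ be $(B_i-\lambda)^{-1}$, extended by zero in row and column $i$. Then
$$Q=\Pi G\Pi^*,\qquad \Pi=\mathrm{Id}-ve_i^*/v_i .$$
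To check this, let $u$ be any vector. The vector $\Pi^*u$ is orthogonal to $v$ and agrees with $u$ outside coordinate $i$. Hence $z=\Pi G\Pi^*u$ satisfies $z_i=0$ and $(H-\lambda)z=\Pi^*u$, which means $z=Qu$.

Since $\Pi^*e_j=e_j-(\bar v_j/\bar v_i)e_i$, we obtain
$$\mu_iQ_{jj}=\mu_iG_{jj}+\mu_jG_{ii}-2\operatorname{Re}(\bar v_iG_{ij}v_j).$$
Flipping $\varepsilon_{ij}$ subtracts $2\bar x_{ij}$ from coordinate $j$ of $h_i$. By (3),
$$s_i^{\,j}-s_i=4\operatorname{Re}(x_{ij}v_j/v_i)+4|x_{ij}|^2Q_{jj}.$$
Define the real symmetric matrix
$$W_{ij}=\mu_iG_{jj}+\mu_jG_{ii}-2\operatorname{Re}(\bar v_iG'_{ij}v_j).$$
Its rank is at most $2+8r\le10r$. The preceding identities combine to give
$$\frac{\mu_i}4\,(s_i^{\,j}-s_i)=\operatorname{Re}(\bar v_ix_{ij}v_j)+|x_{ij}|^2W_{ij}-2|x_{ij}|^2\operatorname{Re}(\bar v_iG''_{ij}v_j). \tag{18}$$

### Step 3: many pairs have no cancellation

Put $\theta_i=v_i/|v_i|$ for $i\in U_0$. Call an ordered pair of distinct indices in $U_0$ **aligned** if it satisfies (16) for these phases and this $W$. The relation is symmetric.

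Sample $m$ indices independently from $\mu$ conditioned on $U_0$. Each atom of this measure is at most $2\beta^2$. So the samples are distinct with probability at least $1-m^2\beta^2\ge1/2$. When they are distinct, Lemma 10 says that at least a fraction $\kappa/4$ of their pairs are aligned. Taking expectations,
$$\sum_{(i,j)\text{ aligned}}\mu_i\mu_j\ge\frac\kappa8\,\mu(U_0)^2\ge\frac\kappa{32}.$$

By (17), the pairs in $U_0\times U_0$ with $|G''_{ij}|>\kappa^3/4$ have $\mu\otimes\mu$-measure at most
$$C\beta^4\|G''\|_{\rm HS}^2\le Cr\beta^2\le Cn^{1/10-1/3}.$$
Remove these from the aligned pairs, and call the remaining set $\mathcal P$. It is symmetric, and for $n$ large its measure is at least $\kappa/64$.

For $(i,j)\in\mathcal P$, the first two terms on the right of (18) do not have opposite signs. The first has absolute value at least $\frac\kappa4|v_iv_j|$. By (2), the third has absolute value at most $\frac\kappa8|v_iv_j|$. Hence
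$$|s_i^{\,j}-s_i|\ge\frac\kappa2\sqrt{\mu_j/\mu_i}\qquad\text{for }(i,j)\in\mathcal P. \tag{19}$$

### Step 4: conclusion

Put
$$t_i=\sum_{j:\,(i,j)\in\mathcal P}\min(\mu_i,\mu_j)\in[0,1].$$
For $i\in U_0$, (3) and (19) give
$$V_i/g_i^2=\mu_iV_i\ge\kappa^2t_i/4.$$
Since $\mathcal P$ is symmetric,
$$\sum_i\mu_it_i\ \ge\sum_{(i,j)\in\mathcal P,\ \mu_j\le\mu_i}\mu_i\mu_j\ \ge\ \frac\kappa{128}.$$
Therefore the indices with $t_i\ge\kappa/256$ have $\mu$-measure at least $\kappa/256$. Each of them satisfies $V_i\ge\kappa^3g_i^2/1024$, which is (S). This proves Proposition 6 and completes the proof of Theorem 1. ∎

## 6. Proof of Corollary 3

The reduction to blocks follows the idea of [Pc, PSSS]. First assume that the $f_i$ are continuous. By Lemma 4, the measure $\mathbb E\,\mathcal N_H$ has density
$$\rho_H(E)=\sum_i\mathbb Ef_i(E+s_i(E)).$$
For each fixed $E$, the matrix $B_i-E$ is almost surely invertible. So $\rho_H$ is continuous, by dominated convergence. For a matrix satisfying the hypotheses of Theorem 1, it follows that $\rho_H(E)\le C\sqrt n$ at *every* $E$.

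Now fix $E$ and a block $\Lambda$, and condition on all entries outside $\Lambda\times\Lambda$. Put
$$\widetilde H=H_{\Lambda\Lambda}+A,\qquad A=-H_{\Lambda\Lambda^c}(H_{\Lambda^c\Lambda^c}-E)^{-1}H_{\Lambda^c\Lambda}.$$
Conditionally, $\widetilde H$ satisfies (D) and (O), with diagonal densities $\tilde f_i(x)=f_i(x-A_{ii})$.

The matrix $(\widetilde H-E)^{-1}$ is the $\Lambda\times\Lambda$ block of $(H-E)^{-1}$. Comparing diagonal entries gives $\tilde s_i(E)=s_i(E)+A_{ii}$. Consequently
$$\sum_{i\in\Lambda}\mathbb Ef_i(E+s_i(E))=\mathbb E\,\rho_{\widetilde H}(E)\le C\sqrt{|\Lambda|}.$$
Sum over the blocks and integrate over $I$.

For general $f_i$, add independent uniform variables on $[-\delta,\delta]$ to the diagonal, with $\delta\le1$. The new densities are continuous and have envelope $u\mapsto F((u-1)_+)$. Each eigenvalue moves by at most $\delta$. Apply the bound to $I+[-\delta,\delta]$ and let $\delta\to0$.

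For the band matrix, partition $\{1,\dots,M\}^d$ into boxes with sides between $W/2$ and $W$. Then $\sum_\alpha\sqrt{|\Lambda_\alpha|}\le M^d(W/2)^{-d/2}$. Apply the first part to $W^{d/2}A+R$ and the interval $W^{d/2}I$. ∎

## 7. Proof of Theorem 2

Put
$$E_k=4^{k+1},\qquad J_k=[E_k,\,E_k+2^{-k}],\qquad f=\sum_{k\ge1}\mathbf 1_{J_k}.$$
Then $f$ is a probability density bounded by one. We use the notation of Section 2 for $R$, and the inequality
$$\|(R-E)^{-1}\|\ge|R_{ii}-E-s_i(E)|^{-1}.$$

(a) Let $n=2^k$, so that $E_k=4n^2$. With probability $(1-1/n)^{n-1}\ge1/e$, exactly one diagonal entry $R_{ii}$ lies in $J_k$. All other diagonal entries are then at distance at least $E_k/2$ from $E_k$. The off-diagonal part of $B_i$ has norm at most $n$, so
$$\|(B_i-E_k)^{-1}\|\le(2n^2-n)^{-1}\le n^{-2}.$$
Since $|h_i|^2\le n$, we get $|s_i(E_k)|\le1/n$. Thus $|R_{ii}-E_k-s_i(E_k)|\le2/n$, which proves (a).

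(b) Fix $n$. Choose $M$ such that, with probability at least $1/2$, all entries of $R$ are at most $M$. For each $i$, consider the event that $R_{ii}\in J_k$ and all other entries are at most $M$. For large $k$ these $n$ events are disjoint, and each has probability at least $2^{-k-1}$. On the $i$th event, again for large $k$,
$$|s_i(E_k)|\le\frac{nM^2}{E_k-nM}\le2^{-k}.$$
Hence, with $T=2^{k-1}$,
$$\mathbb P\big(\|(R-E_k)^{-1}\|\ge T\big)\ge n2^{-k-1}=\frac n{4T}.\qquad∎$$

## Appendix. Proof of Theorem 7

No novelty is claimed here. The theorem is due to [OAI], and the argument below is a reconstruction of the operator method that I recall from that work.

Give functions on $\{\pm1\}^N$ the counting inner product. Let
$$\mathcal V_k=\{|p|^{1/2}\phi:\deg\phi\le k\},\qquad \mathcal V_{-1}=0.$$
Let $\Pi_k$ be the orthogonal projection onto $\mathcal V_k\ominus\mathcal V_{k-1}$; it has rank $\binom Nk$. Define the real symmetric matrix
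$$M=\sum_{k=0}^N(k-N/2)\Pi_k,$$
whose rows and columns are indexed by the points of the cube.

Let $Z_j$ be multiplication by $x_j$. It is self-adjoint and maps $\mathcal V_k$ into $\mathcal V_{k+1}$, so $\Pi_kZ_j\Pi_l=0$ for $|k-l|>1$. With $U=e^{\mathrm i\pi M/2}$, this gives
$$UZ_jU^*-U^*Z_jU=2\mathrm i\,[M,Z_j].$$
Thus $\|[M,Z_j]\|\le1$. Each row of this commutator has norm at most one, so
$$\sum_{y:\,y_j\ne x_j}M_{xy}^2\le\tfrac14\qquad\text{for all }x,j. \tag{20}$$

Let $m_l=2^{-N}\sum M_{xy}^2$, summed over ordered pairs at Hamming distance $l$. Then $\sum_lm_l=2^{-N}\operatorname{Tr}M^2=N/4$, while (20) gives $\sum_ll\,m_l\le N/4$. Hence $\sum_{l\ge2}m_l\le m_0$, and
$$2^{-N}\sum_{x\sim y}\big(\tfrac14-M_{xy}^2\big)=\tfrac N4-m_1\le2m_0 ,$$
where the sum is over ordered pairs of neighbors. Each summand is nonnegative by (20).

Let $\mathcal I$ be the quantity to be bounded. Let $m_*$ be the part of $m_1$ coming from pairs with $p(x)p(y)<0$. Restricting the last sum to those pairs gives $\mathcal I/4\le m_*+2m_0$.

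Let $J$ be multiplication by $\operatorname{sgn}p(x)\prod_jx_j$. This function takes equal values at the two points of each such pair. Therefore $2^{-N}\|MJ+JM\|_{\rm HS}^2\ge4(m_0+m_*)$, and
$$\mathcal I\le2\cdot2^{-N}\|MJ+JM\|_{\rm HS}^2=2\sum_{k,l}(k+l-N)^2\pi_{kl},\qquad \pi_{kl}=2^{-N}\|\Pi_kJ\Pi_l\|_{\rm HS}^2 .$$

Since $J$ is orthogonal, $(\pi_{kl})$ is a probability distribution with both marginals $\operatorname{Bin}(N,\frac12)$. It vanishes when $k+l+d<N$, because $\prod_jx_j$ is orthogonal to all polynomials of degree less than $N$. Under this distribution put $X=k-N/2$ and $Y=N/2-l$. These variables have the same law, $\mathbb E|X|\le\sqrt N/2$, and $X-Y\ge-d$.

The function $\psi(u)=u|u|$ satisfies $(u-u')^2\le2(\psi(u)-\psi(u'))$ for $u\ge u'$. Hence
$$
\begin{aligned}
\mathbb E(X-Y)^2+d^2=\mathbb E(X-Y+d)^2&\le2\,\mathbb E\big[\psi(X+\tfrac d2)-\psi(Y-\tfrac d2)\big]\\
&=4\,\mathbb E\int_{-d/2}^{d/2}|X+u|\,du\ \le\ 2d\sqrt N+d^2 .
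\end{aligned}
$$
Thus $\mathcal I\le2\,\mathbb E(X-Y)^2\le4d\sqrt N$, which implies the stated bound. ∎
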